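\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\DV}{DV}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ME}{\mathcal E}
\newcommand{\MF}{\mathcal F}
\newcommand{\MC}{\mathcal C}

\begin{document}

\title{Voronoi's Conjecture in Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Voronoi conjectured that every convex polytope which tiles $\R^d$ by
translations is an affine image of the Dirichlet-Voronoi cell of a lattice.
This was known for $d\le 5$, and it is proved here for $d=6$. Consequently,
every six-dimensional body attaining equality in Minkowski's first theorem
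is a linear image of a Dirichlet-Voronoi cell. The proof quotes the
five-dimensional case and otherwise needs no computer calculation.
\end{abstract}

\section{Introduction}

A {\em parallelohedron} is a convex polytope which tiles $\R^d$ by
translations. By the theorem of Venkov \cite{ven54} and McMullen \cite{mcm}
it is centrally symmetric and has a face-to-face tiling, whose translation
vectors form a lattice. The standard example is the {\em Dirichlet-Voronoi
cell} $\DV(L)$ of a lattice $L$, the set of points for which the origin is a
nearest point of $L$.

If a convex body $K=-K$ has no non-zero point of $L$ in its interior, then
$\vol K\le 2^d\det L$ by Minkowski's first theorem, with equality exactly
when $\frac12K+L$ is a tiling. Hern\'andez Cifre, Sch\"urmann and Vallentin
\cite{hsv} showed that among these bodies, for each volume, an intersection
of $\DV(2L)$ with a ball has least diameter. At the largest volume all
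competitors in their problem are parallelohedra, and the basic question is
whether there are any besides the linear images of Dirichlet-Voronoi cells.

\begin{conjecture}[Voronoi, 1908]\label{conj}
Every parallelohedron is an affine image of the Dirichlet-Voronoi cell of a
lattice.
\end{conjecture}

In Theorem~\ref{main} we prove the conjecture for $d=6$. It was proved for
$d\le4$ by Delone \cite{del} and for $d=5$ by Garber \cite{gar}, see also
\cite{gm}. In arbitrary dimension it is known for zonotopes \cite{erd}, under
the local conditions of Voronoi \cite{vor}, Zhitomirskii \cite{zhi} and
Ordine \cite{ord}, and under a homological condition of Garber, Gavrilyuk and
Magazinov \cite{ggm}.

Several of our tools come from this work. Canonical scalings are due to
Voronoi and dual cells to Delone. The balancing condition in
Section~\ref{sec:four} refines Ordine's study of incoherent parallelograms.
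Counting parity classes in order to find a free direction is the method of
\cite{gar,gm}. What we add is an obstruction theory for scalings, with a
vanishing result (Lemma~\ref{tubes}) that disposes of most product cells at
once. This makes a classification of the dual cells unnecessary.

\section{Main Results}

We fix a parallelohedron $P=-P$ with face-to-face tiling $P+L$. The tiling is
invariant under the group $\Gamma$ of maps $x\mapsto\lambda\pm x$,
$\lambda\in L$. A face $G$ of codimension $k$ determines the {\em $k$-cell}
\[
D=\{p\in L: G\subseteq P+p\},
\]
and we write $G=D^*$. Ordered by inclusion, the cells are the faces of a
regular cell decomposition of $\R^d$ dual to the tiling. Nothing is assumed
about their convex hulls. The $1$-cells $\{p,p+b\}$ are the {\em edges}, and
we use this word for their vectors $b$ too. Let $n_b$ be the linear form
which equals $1/2$ on the facet $P\cap(P+b)$, so that $n_b(b)=1$. A $2$-cell
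is a triangle or a parallelogram; the word {\em square} is reserved for
parallelograms that are cells. A $3$-cell is a tetrahedron, an octahedron, a
pyramid over a square, a triangular prism or a cube \cite{del}.

A {\em scaling} of a cell, or of the whole complex, is a positive function
$w$ on its edges which agrees on opposite sides of each square and satisfies
\[
w(a)n_a+w(b)n_b+w(c)n_c=0
\]
for each triangular $2$-cell with sides $a+b+c=0$. Conjecture~\ref{conj}
holds for $P$ if and only if the whole complex has a scaling (\cite{vor}, see
\cite[\S2]{ggm}). Every $3$-cell has a scaling. This is clear for prisms and
cubes, and for the other types see \cite[\S3]{ggm}.

\begin{theorem}\label{main}
Every six-dimensional parallelohedron is an affine image of the
Dirichlet-Voronoi cell of a lattice.
\end{theorem}

A vector $u\neq0$ is a {\em free direction} if $P+[-u,u]$ is a
parallelohedron. This happens if and only if every triangular $2$-cell has a
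side $b$ with $n_b(u)=0$ \cite{gri04,dgm}. Most of the paper is devoted to
the following statement.

\begin{theorem}\label{nonfree}
If $d=6$ and $P$ has no free direction, then the complex of cells has a
scaling.
\end{theorem}

In Section~\ref{sec:free} we deduce Theorem~\ref{main} from
Theorem~\ref{nonfree}. The latter is proved in
Sections~\ref{sec:cells}--\ref{sec:end}, by constructing scalings on the
cells of dimension $4$, $5$ and $6$ in turn.

\section{Proof of Theorem~\ref{main}}\label{sec:free}

We need a theorem of Magazinov \cite[\S1.4]{mag}: {\em if all facet vectors
of a Dirichlet-Voronoi cell lie in the union of two linear hyperplanes, then
the cell is a direct product of polytopes of smaller dimension.}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{nonfree} we may assume that $P$ has a free direction $u$. The
conjecture for $P+[-u,u]$ implies the conjecture for $P$ (\cite{gri06}, see
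\cite[\S2.3]{gar}), so we replace $P$ by this sum. Its tiling consists of
layers (\cite{ven59}, \cite[\S3]{mag}). In suitable coordinates
$\R^5\times\R u$ we have $L=L_0\oplus\Z(z,h)$ with $L_0\subset\R^5$ and
$h>0$. The projection $Q$ of $P$ tiles $\R^5$ face-to-face by $L_0$. The
layers $P+L_0$ and $P+L_0+(z,h)$ meet in the graph of an $L_0$-periodic
piecewise linear function $\psi$. By \cite{gar} there is an inner product
with $Q=\DV(L_0)$.

Let $X$ be the union of the facets of $Q+L_0$ and put $X_y=X+y$; sets of
dimension at most $3$ are ignored. The {\em bend} of a continuous piecewise
linear function is the drop of its normal derivative across a wall. The
function has {\em type $y$} if its bend is positive on $X\setminus X_y$,
negative on $X_y\setminus X$ and zero elsewhere. The description of the
$2$-cells shows that $\psi$ has type $z$. The function
\[
\psi_y(x)=\tfrac12\dist(x-y,L_0)^2-\tfrac12\dist(x,L_0)^2
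\]
has type $y$, and its non-zero bends are $\pm\|t\|$, where $t$ is the facet
vector of the wall.

Let $\MC$ be the cone of periodic piecewise linear functions whose bend is
$\ge0$ on $X\setminus X_z$, $\le0$ on $X_z\setminus X$ and zero elsewhere.
Every $\phi\in\MC$ has some type. Indeed, for large $h'$ the set
$\{(x,s):x\in Q,\ \phi(x+z)-h'\le s\le\phi(x)\}$ is convex and tiles by
translations. So it has a face-to-face tiling. This contains its translates
by $L_0$, and the graph of $\phi$ bounds that layer.

Write $L_0=\bigoplus L_k$ as an orthogonal sum of indecomposable lattices.
Then $\psi_y=\sum\psi_{y_k}$, and each summand bends only on the walls of its
own factor. For every $k$ with $z_k\notin L_k$ choose $c_k>0$ maximal such
that $\phi=\psi-\sum c_k\psi_{z_k}$ lies in $\MC$. Suppose that $\phi$ is not
constant. It has a type $y$, with $y_k\notin L_k$ for some $k$. By maximality
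$\psi_{y_k}$ bends on a proper part of the set where $\psi_{z_k}$ does. So
$\psi_{z_k}-\psi_{y_k}$ is a non-constant member of $\MC$, of a type $y'$
with $y'_k\notin L_k$, and it bends only where $\psi_{y_k}$ does not.

Hence each facet $F$ of $\DV(L_k)$ is covered by $F+L_k+y_k$ and
$F+L_k+y'_k$. Choose the representatives $y_k,y'_k$ in $\DV(L_k)$. Let $t/2$
be the center of $F$, and say $t/2\in F+v$ with $v\in y_k+L_k$. Then
$t/2\pm v\in F$, so $t\perp v$ and $v\pm t/2\in\DV(L_k)$. If $v\ne y_k$,
then $v$ lies on the bisector of $0$ and $v-y_k$, which supports $\DV(L_k)$.
In either case $t\perp y_k$. Thus every facet vector of $L_k$ is orthogonal
to $y_k$ or to $y'_k$, contrary to Magazinov's theorem.

So $\phi$ is constant. After multiplying the inner product on $L_k$ by $c_k$
we have $\psi=\psi_z+\mathrm{const}$. The upper facet of $P$ with facet
vector $(\lambda+z,h)$ then has normal $(\lambda+z,1)$. Therefore $P=\DV(L)$
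for the quadratic form $\|x\|^2+s^2/h$.
\end{proof}

\section{Cells and Their Factors}\label{sec:cells}

From now on $d=6$ and $P$ has no free direction. Congruences are taken modulo
$2L$. A {\em class} is an element of $L/2L=\mathbb F_2^6$, and we say that a
lattice point lies in a set of classes if its class does. We write $D^{(2)}$
and $D^{(3)}$ for the sets of classes of $D+D$ and $D+D+D$. The following
facts are standard, compare \cite[\S\S2--3]{gar}.

\begin{enumerate}
\item[(C1)] A non-empty intersection of cells is a cell. The faces of a
$k$-cell through a vertex $p$ form the face lattice of a $(k-1)$-polytope,
the {\em vertex figure}. So $p$ lies on at least $k$ edges. If it lies on
exactly $k$, then any $m$ of them span an $m$-face.

\item[(C2)] If $p,q$ lie in a cell, the smallest cell $[p,q]$ containing them
belongs to the face $(P+p)\cap(P+q)$. Both are symmetric about $(p+q)/2$.
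Hence $[p,q]$ and $[r,s]$ are translates whenever $p+q\equiv r+s$. In
particular, distinct points of a cell are incongruent, and if $p-q$ is
congruent to an edge $b$, then $p-q=\pm b$.

\item[(C3)] If a cell $D$ contains the edge $\{p,p+b\}$, then
$0\le n_b(q-p)\le1$ for all $q\in D$. The value is $0$ exactly if
$q+b\in D$, and $1$ exactly if $q-b\in D$. (Evaluate $n_b$ at $x-q\in P$,
where $x\in D^*$.)

\item[(C4)] If every point of $D$ lies on an edge $\pm b$ of $D$, then near
$D^*$ the tiles are cylinders in direction $b$ cut by one hyperplane. So
$D=E\cup(E+b)$ for a cell $E$, and $D$ has the faces of a product. We call
$D=E\times b$ a {\em $b$-prism}.
\end{enumerate}

Two edges $a,b$ of $D$ issuing from $p$ are {\em orthogonal}, $a\perp b$, if
$p+a+b\in D$. By (C3) this is equivalent to $n_a(b)=0$ and to $n_b(a)=0$. Any
$m$ pairwise orthogonal edges at $p$ span $2^m$ points of $D$, which we call
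an {\em $m$-box}. A box need not be a cell. The cell of a facet of $D^*$ has
the form $D\cup Y$, and $Y$ is the set of {\em new points} of that facet.

\begin{lemma}\label{parity}
Let $D$ be a $k$-cell, $k\le5$, and let $Y,Y'$ be the sets of new points of
two distinct facets of $D^*$.
\begin{enumerate}
\item[i)] A point of $D^{(3)}$ which lies in a cell containing $D$ belongs to
$D$. In particular $D^{(3)}\ne L/2L$.
\item[ii)] If the two facets are not parallel, then $Y+Y'$ avoids $D^{(2)}$.
\item[iii)] $Y\cup Y'$ meets at least $\min\{|Y|+|Y'|,k+1\}$ classes.
\item[iv)] The forms $n_b$ of the edges in any hyperplane of $L/2L$ have rank
$6$. In particular $D^{(2)}$ contains no hyperplane, and $D$ contains no
$4$-box.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in D$ and let $c$ lie in a cell containing $D$. The faces $[c,p]^*$
and $D^*$ of $P+p$ intersect. So if the first is parallel to all directions
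of the second, then $c\in D$. By (C2) this applies when $c+p\in D^{(2)}$. It
also applies when $c+p\equiv c'+q$ with $q\in D$ and with $c,c'$ new points
of non-parallel facets. This gives i) and ii).

Suppose that $c\in Y$ and $c'\in Y'$ are congruent. They are distinct, so a
neighbor $p\in D$ of $c$ satisfies $c+c'=2p$ by (C2). Thus $c$ has at least
$k$ neighbors in $Y$, which gives iii).

Every triangle has a side in a given hyperplane, so a common non-trivial zero
of the forms in iv) would be a free direction. The edges in $D^{(2)}$ occur
in $D$, and their forms are constant on $D^*$. Finally, a $5$-cell containing
a $4$-box has a further point by (C1), so its sums would cover a hyperplane.
\end{proof}

\begin{lemma}\label{two}
Let two squares $s,s'$ of a cell $D$ meet only in the vertex $0$. Their four
edges at $0$ span a $4$-dimensional subspace $H$ of $L/2L$, and the points of
$D$ in $H$ are the sums of the pairwise orthogonal subsets of these edges.
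\end{lemma}

\begin{proof}
By (C2), a non-zero class common to $s$ and $s'$ would give a common edge.
Let $q\in D$ with $q\equiv x+y$, $x\in s$, $y\in s'$. Then $[q,y]$ is a
translate of $[0,x]$, and $[q,x]$ is a translate of $[0,y]$. Linear
independence gives $q=x+y$, and (C3) gives the orthogonality.
\end{proof}

Call two edges of a cell equivalent if they lie in a triangular $2$-face or
are opposite in a square face. The generated equivalence classes are the
{\em families} of the cell. Two scalings differ by a constant factor on each
family.

\begin{lemma}\label{factors}
A cell $D$ with $\dim D\le5$ which has a scaling is a direct sum of cells,
one for each family. If two of these factors are not segments, then $D$ is a
product of two triangles, or of a triangle and a tetrahedron.
\end{lemma}

\begin{proof}
Fix a family. The $1$-cochains which are $w(a)n_a$, respectively $a$, on its
edges and zero on the others are closed. So they are the coboundaries of
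functions $g$ and $\varphi$ on $D$. Let $a,b$ be edges at $p$, with only $a$
in the family. The form $g(p+a)-g(p+b)=w(a)n_a$ is a combination of forms of
edges of $[p+a,p+b]$. Hence it has the same value on $D^*$ and at
$p+(a+b)/2$, that is, $a\perp b$. The functions $\varphi$ show that opposite
sides of the resulting parallelogram lie in the same family. Thus edges of
different families commute, and $D=p+D_1+\dots+D_m$ is a direct sum in which
every face is a product set.

The set $p+D_1$ is a cell. Otherwise the smallest cell $E$ containing it
contains $p+D_1+b$ for an edge $b$ of another family. Moving a relative
interior point of $E^*$ slightly in direction $-b$ then gives a smaller one.

A $3$-cell has at least $4$ points. Its sums cover $7$ classes if it is a
tetrahedron, and a $3$-dimensional subspace otherwise. By (C2), the class of
a difference in $D$ determines the classes of its components. So two factors
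of dimension $\ge3$ would give $|D^{(2)}|+|D|\ge49+16>64$, whereas $c+D$
avoids $D^{(2)}$ for a new point $c$. Hence one of two non-segment factors is
a triangle $\Delta$. Its forms have rank $2$ on its plane, where the other
forms vanish. So $D=\Delta\times E$ has the faces of a product, and
$\dim E\le3$. If $\dim E=3$, then $E$ is a tetrahedron by
Lemma~\ref{parity}\,iv).
\end{proof}

A $4$-cell which is a product of two triangles is called a {\em duoprism}.

\section{Obstructions}

Let $\ME(D)$ be the space of real functions on the families of $D$, and let
$\MF(D)$ be its quotient by the constants. We use chains $\sum D\otimes f_D$
with coefficients in $\ME$ or $\MF$ and boundary
$\partial(D\otimes f)=\sum_E[D:E]\,E\otimes f|_E$. Coefficients are in $\MF$
unless stated otherwise.

Let $K$ be a $k$-cell with $k\ge4$. Its {\em link} is the subdivided sphere
$S^{k-1}$ which the tiling induces around $K^*$. We also allow $K=L$ with
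$k=7$. Then the facets of $K$ are the $6$-cells, the link is the tiling
itself, and chains are locally finite. Suppose that scalings $w_D$ of all
$(k-1)$-cells have been chosen. Taking geometric means, we always make this
choice $\Gamma$-invariant. The {\em obstruction} is the $(k-2)$-chain
\[
\Sigma(K)=\sum_{D,E}[K:D]\,[D:E]\;E\otimes\log w_D|_E .
\]
Its coefficient on $E$ compares the two facets containing $E$. It is a
cycle, and
\begin{equation}\label{cocycle}
\sum_K[K':K]\,\Sigma(K)=0\qquad\text{for every $(k+1)$-cell }K'.
\end{equation}

\begin{lemma}\label{glue}
If $\Sigma(K)=\partial\sum[K:D]\,D\otimes f_D$, then $K$ has a scaling which
is proportional to $e^{-f_D}w_D$ on each facet $D$. Also, every $(k-1)$-cycle
in a cell $K$ has the form $\partial(K\otimes f)$.
\end{lemma}

\begin{proof}
The modified scalings of adjacent facets are proportional on their common
face. The facets containing a given face are connected under adjacency, so
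every proper face of positive dimension receives a well-defined ray of
scalings. These rays form a local system on the codimension one skeleton of
the link. That skeleton is simply connected, so there is a global section.
The same argument glues functions that agree up to additive constants.
\end{proof}

On a $b$-prism the edges $\pm b$ form a family, whose indicator we denote by
$1_b$. A {\em tube} is a chain $(\gamma\times b)\otimes1_b$, where $\gamma$
is a real cycle composed of bases of $b$-prisms. A $(k-2)$-chain in $K$ can
be read as a $1$-cochain on the link. We call it {\em symmetric} if this
cochain is invariant under the stabilizer of $K$ in $\Gamma$. The obstruction
is symmetric.

\begin{lemma}\label{tubes}
If $(\gamma\times b)\otimes1_b$ is a symmetric $(k-2)$-dimensional tube in
$K$, then $\gamma=\partial\beta$, where $\beta\times b$ is a chain of facets
of $K$. Hence a cell whose obstruction is homologous to a sum of tubes has a
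scaling.
\end{lemma}

\begin{proof}
First let $K=L$. Let $B$ be the group generated by the edges $a$ for which
$a\times b$ is a square, and put $L'=B+\Z b$. Treating the cosets of $B$
separately, we may assume that $\gamma$ is supported in $B$. Let $W$ be the
hyperplane of $F=P\cap(P+b)$ and let $U$ be the interior of $F+B$ in $W$. It
is the union of the open faces dual to the $b$-prisms with base in $B$. So
$\gamma$ is a real $1$-cocycle, vanishing outside $U$, on the subdivision of
$W$ cut out by the tiling. It is the coboundary of a function $\mu$ which is
constant on each component of $W\setminus U$. If these constants agree, then
subtracting them from $\mu$ gives $\beta$.

Let $\pi$ be the projection to $W$ along $b$. The tiles of $L'$ cover
$F+B+\R b$ and meet $W$ only in $F+B$. Therefore
\[
W\setminus U=\bigcup_{c\notin L'}\pi(P+c).
\]
The tiles of each coset of $L'$ have a connected union. In the Cayley graph
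of $L/L'$ defined by the edges, two neighbors $g,g'$ of $0$ are joined
through $g+g'$, which is not $0$ unless $g'=-g$. So $W\setminus U$ is
connected, or it has two components which are exchanged by $x\mapsto b-x$. By
symmetry $\mu(b-x)-\mu(x)$ is constant, hence zero. The constants agree in
both cases.

Now let $K$ be a cell. We argue in the same way with the tangent cones $C_q$,
$q\in K$, at a relative interior point $x$ of $K^*$, taken modulo the
directions of $K^*$. Here $W$ is the sphere $S^{k-2}$ in $\ker n_b$, which is
simply connected. The complement of $U$ is cut out by the cones $\pi(C_c)$
with $c\pm b\notin K$. Such a cone $C_c$ does not contain $b$. Otherwise, for
an edge $\{q,q+b\}$ of $K$, the face $[c,q+b]^*$ of $P+q+b$ would contain the
whole segment $[x,x+b]$, so that $c-b\in K$. Likewise $-b\notin C_c$. Two
cones $C_c,C_{c'}$ share a ray unless $[c,c']=K$. So the complement is
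connected, or $K$ is centrally symmetric and there are two antipodal
components. We conclude as before.

For the last assertion, average the tubes over the stabilizer of the cell and
apply Lemma~\ref{glue}.
\end{proof}

Suppose that $k\ge5$ and that a $(k-2)$-cycle is written as
\begin{equation}\label{form}
\Sigma=\sum_b(\Sigma_b\times b)\otimes1_b
\end{equation}
with real chains $\Sigma_b$, one for each pair $\pm b$. Read the right hand
side with coefficients in $\ME$. Its boundary is then $M\otimes1$, where $M$
is a real cycle supported on cells all of whose factors are segments. We call
$M$ the {\em residue}. If $M_b\times b$ is the part of $M$ on $b$-prisms,
then
\begin{equation}\label{residue}
M_b=\partial\Sigma_b .
\end{equation}
In particular, $\Sigma$ is a sum of tubes if $M=0$.

\section{Cells of Dimension Four}\label{sec:four}

\begin{proposition}\label{four}
Every $4$-cell $D$ has a scaling.
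\end{proposition}

\begin{proof}
A $2$-chain is a combination of terms $(a\times b)\otimes1_b$. Assign to such
a term, based at $p$, the weight $1$ at $p$ and $p+a+b$ and the weight $-1$
at $p+a$ and $p+b$. The chain is {\em balanced} if the total weight of every
vertex is zero. Tubes are balanced. So is $\Sigma(D)$: the increments of
$\log w_E$ around each $2$-face of a vertex figure sum to zero, and the two
contributions of each triangle cancel. We show that $\Sigma(D)$ is a sum of
tubes.

\smallskip
{\em Step 1. If no two squares of a cell meet in exactly one vertex, then
every balanced chain in it is a sum of tubes.} This applies in particular to
cells of dimension at most $3$.

The squares at a vertex pairwise share an edge. So they all share one edge,
or they are three faces of a $3$-box. In the second case the six faces of the
box are squares and no other square meets them. The balanced chains on these
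six form a $2$-dimensional space spanned by tubes. Away from such boxes, take
two squares of the support with a common edge $b$. By balancing, the opposite
edge of either one lies in a further square of the support, since a neighbor
across a transversal side would produce a box. Continuing, we close up a
tube. Subtracting a multiple of it shrinks the support.

\smallskip
We may now assume that $D$ contains squares $s,s'$ as in Lemma~\ref{two}.

\smallskip
{\em Step 2. Suppose that $D$ lies in $H$.} The non-orthogonal pairs among
the four edges form a subgraph of a $4$-cycle. If it has an isolated vertex
$e$, then $D=E\times e$. Tubes around cubes remove the squares of $E+e$ from
a balanced chain. Its part on $e$-prisms is then a tube, and Step~1 applies
to the rest. Otherwise the graph is a $4$-cycle, a path or a matching. Then
$D$ has $7$, $8$ or $9$ points and $2$, $5$ or $9$ squares, whose weight
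vectors have rank $2$, $3$ or $4$. The tubes have rank $0$, $2$ or $5$, so
they span the balanced chains.

\smallskip
{\em Step 3. If $D$ has a point $v\notin H$, then some side of the polygon
$D^*$ has at most two new points.}

We have $H\subseteq D^{(2)}$ and $H\cup(v+H)\subseteq D^{(3)}$. By
Lemma~\ref{parity}, new points lie in the two other cosets of $H$, and
non-parallel sides use different cosets. So $D^*$ is a parallelogram. Let
$S_1,S_2$ be the sets of classes of new points of its two pairs of sides. By
Lemma~\ref{parity}\,ii), $S_1+S_2+v$ lies in $H\setminus(s\cup s')$, which is
a $3\times3$ grid in $\mathbb F_2^2\times\mathbb F_2^2$. If all sides had
three or more new points, then $|S_1|,|S_2|\ge5$. So $S_1$ would take three
values in one coordinate. This forces $S_2$ to be constant in that
coordinate, which is impossible.

\smallskip
{\em Step 4. Suppose that $K=D\cup Y$ is a $5$-cell with $|Y|\le2$.}
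By (C1), a square of $K$ which is not in $D$ has $Y$ as an edge, say of
direction $b$. Call these squares new.

Let $D'\ne D$ be a facet of $K$ and $E=D\cap D'$, so that $\dim E\le3$. If
$E$ contains no square, then balancing at the points of $E$ gives
$\Sigma(D')=0$. Otherwise any two parallel edges of $E$ are joined by a
sequence of squares of $E$. Hence tubes remove the new squares from
$\Sigma(D')$, and Step~1 applies to the rest.

By \eqref{cocycle}, $\Sigma(D)$ is a sum of tubes in $K$, one for each
direction. A tube of direction other than $\pm b$ contains no new square,
since the transversal sides of a new square lie in no other square. Therefore
the tube of direction $b$ contains none either, and all the tubes lie in $D$.
\end{proof}

\section{Cells of Dimension Five}

\begin{proposition}\label{five}
Every $5$-cell $K$ has a scaling.
\end{proposition}

\begin{proof}
By Lemma~\ref{factors}, $\Sigma(K)$ has the form \eqref{form}. Its residue
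$M$ is a cycle of squares. Call a cycle of squares {\em small} if it bounds a
cube, or lies in a $4$-face $E$ of $K$ which is not centrally symmetric. A
small cycle $M'$ is the residue of a boundary. For a cube $C$, use
$C\otimes1$, which is zero in $\MF$. In the other case Lemma~\ref{tubes}
gives $M'_b=\partial\Sigma'_b$ in $E$ for all $b$, and the resulting
$3$-cycle \eqref{form} is a boundary by Lemma~\ref{glue}. So it suffices to
write $M$ as a combination of small cycles.

\medskip
{\bf Case 1: $K$ contains a $3$-box.}
Let $C$ be any $3$-box in $K$, with vertex $0$ and edges $a,b,c$. The image
of $K$ in $(L/2L)/\langle a,b,c\rangle=\mathbb F_2^3$ contains no affine
plane. Indeed, a plane through $0$ contradicts Lemma~\ref{parity}\,iv), and
any other plane contradicts Lemma~\ref{parity}\,i). So the image has at most
four points, and by (C2) every square of $K$ has a side $\pm a$, $\pm b$ or
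$\pm c$.

For any other direction $t$, each component of $M_t$ lies in a translate of a
face of $C$, by (C3). So $M_t$ bounds a chain of $2$-faces of such
translates. Subtracting from $M$ the boundaries of the corresponding boxes,
we are left with a cycle in disjoint translates of faces of $C$. Hence
$M=\sum m_C\,\partial C$ as a formal chain of parallelograms, where $C$ now
runs over all $3$-boxes in $K$. We show that $m_C=0$ if $C$ is not a cell.

Suppose that a $2$-face $F$ of $C$ is not a square. The cell spanned by $F$
contains an octahedron $O\supset F$, which fills six classes of a coset of a
$3$-dimensional subspace. If $F$ lay in a second box, $K$ would contain three
translates of $O$. Distinct translates share at most two points, so they lie
in distinct cosets, and $K^{(2)}$ would contain a hyperplane. Thus $F$ lies
only in $C$, and $m_C=0$.

Suppose that all $2$-faces of $C$ are squares, but the cell spanned by $C$
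contains a further antipodal pair $v,v'$. Group the points of $K$ by cosets
of $\langle a,b,c\rangle$. By (C2) and (C3), a group containing one of the
edges $a,b,c$ lies in a coset of $\Z a+\Z b+\Z c$, and its set of classes is
invariant under that edge. So the group of $v$ and $v'$ contains no such
edge. There are at most two further groups besides $C$. If all three
directions occurred in them, then the sums of two groups other than $C$ would
cover a third coset, and $K^{(2)}$ would contain a hyperplane. So one
direction, say $b$, occurs only in $C$. Then $\Sigma_b=0$, and
\eqref{residue} gives $m_C=0$.

\medskip
{\bf Case 2: $K$ contains no $3$-box.}
Consider any non-zero cycle of squares in $K$. At each of its vertices the
squares define a graph on the edges, with minimum degree at least $2$ and
without triangles. Take a path $a',b,a,b'$ in this graph, at the vertex $0$
say. Put $\Delta=\{0,a,a'\}$, $\Delta'=\{0,b,b'\}$, let $A,B$ be their spans
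in $L/2L$, and let $H=A\oplus B$. By Lemma~\ref{two} the part $K_0$ of $K$ in
$H$ is $\Delta+\Delta'$, with the point $a'+b'$ removed unless $a'\perp b'$.

Edges in $H$ are called {\em horizontal}, and the non-empty parts of $K$ in
other cosets of $H$ are called {\em fibers}. By Lemma~\ref{parity} there are
at most two fibers, and the classes of each lie in a translate of
$H\setminus K_0$. If there are two fibers $K_1,K_2$, then
\begin{equation}\label{ends}
c+K_1+K_2\subseteq H\setminus K_0
\end{equation}
for every new point $c$ of either end of $K^*$.

\smallskip
{\em We claim that some such path has $a'\perp b'$.} Assume not, and continue
the path by edges $v,v'$. The edge $v$ is not horizontal, say $v\in K_1$. The
edge $v'$ is horizontal. Otherwise $v+v'\in K_0$, and the square $[0,v+v']$
would contain a horizontal edge. The assumption leaves only $v'=a'$. So every
path closes up to a pentagon.

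At the vertex $v$ there is thus a pentagon $a',-v,b',x,y$. Two classes of
$H\setminus K_0$ which differ by $b'$ lie in $a+a'+B$. If $v+x\in K_1$, this
gives $x\equiv b$ or $x+b'\equiv b$. The first is impossible because
$b\not\perp b'$, and the second because a diagonal is not an edge. If
$v+x\in K_2$, then $K_1+K_2$ contains a parallelogram with sides $a',b'$,
against \eqref{ends}. So $v+x$ and $v+x+b'$ lie in $K_0$, which gives
$v+x=a$. Likewise $v+y=b$. But then the square $x\times y$ equals
$[a,b]=a\times b$, which does not contain $v$. This proves the claim.

\smallskip
For such a path $K_0=\Delta+\Delta'$, and $H\setminus K_0$ is a {\em cross}:
the union of two {\em arms}, a coset of $A$ and a coset of $B$. It has seven
classes, so $K$ contains no translate of $-K_0$. Since the claim holds for
any cycle, every cycle of squares in a $4$-face of $K$ is small. We assume
$M\ne0$ and fix such a set $K_0$.

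The pair $\{a,a'\}$ is an edge. Otherwise $[a,a']$ contains a further
antipodal pair, and this pair plus $\Delta'$ does not fit into a cross. The
same holds for $\{b,b'\}$. So the non-zero classes of $A$ and $B$ are edges,
and the other nine classes of $H$, the {\em mixed} ones, are not. A fiber
contains no translate of one of the nine parallelograms of $K_0$. From (C2)
we get:
\begin{enumerate}
\item[$(*)$] Two points of a fiber with a mixed difference are symmetric
about the center of the corresponding parallelogram of $K_0$, which is
therefore not a square.
\end{enumerate}
Every square has a horizontal side, since it meets at most three cosets of
$H$. We distinguish three possibilities.

\smallskip
(a) {\em There are two fibers, not both single points.} A cross meets a
proper translate in at most four classes. By \eqref{ends} and
Lemma~\ref{parity}\,iii), there is a $6$-cell $K'=K\cup Y$ with $|Y|\le2$.
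Squares meeting $Y$ have $Y$ as an edge, so no cycle of squares meets $Y$. In
particular $K'$ has no cubes, and residues are unique. By \eqref{cocycle},
$M$ is a combination of the residues of the other facets $D$ of $K'$. These
lie in the proper faces $D\cap K$ of $K$, so they are small.

\smallskip
(b) {\em Case (a) fails and $M$ has a non-horizontal edge $t$.} Then $M_t$ is
a cycle of horizontal edges with copies in $K_0$ and in a fiber. So there is
one fiber $K_1$, and it contains, say, $\Delta+v$. By (C2) it has no fourth
point on this arm. Suppose it has a point $c$ on the other arm only. If $c$
is adjacent to a point of $\Delta+v$, then (C3) produces a parallelogram in
$K_1$. Otherwise $(*)$ says that $c+v+2i$ is the same for all $i\in\Delta$.
Both are impossible, so $K=\Delta+(\Delta'\cup\{v\})$. Every vertex lies on
five edges, and $M$ is a combination of tori
$\partial\Delta\times\partial\Delta''$. These lie in $4$-faces by (C1).

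\smallskip
(c) {\em Cases (a) and (b) fail.} Then $M$ is a multiple of
$\partial\Delta\times\partial\Delta'$, and we show that $K_0$ lies in a
$4$-face. By $(*)$ every fiber lies on one arm. If there is one fiber and it
is a point, an edge or a translate of $\Delta$ or $\Delta'$, then some vertex
of $K_0$ lies on only five edges, and (C1) applies.

There remain two single points, or one translate of $-\Delta$ or $-\Delta'$.
In both cases all squares lie in $K_0$, so by \eqref{residue} the six prisms
in $K_0$ are cells. Some $p\in K_0$ has at most two non-horizontal edges, and
they lie in a common proper face: take a facet through the two single points,
respectively the cell spanned by two opposite triangles. The vertex figure at
$p$ is a $4$-polytope in which any three of the four horizontal vertices form
a $2$-face. If the hyperplane of these four separated two remaining vertices,
the segment between those would meet the interior. So the four form a facet.
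\end{proof}

\section{Duoprisms}

Let $Z=\Delta+\Delta'$ be a duoprism with $0\in\Delta\cap\Delta'$. As before,
$A,B$ are the spans of the two triangles in $L/2L$, $H=A\oplus B$, and
$H\setminus Z$ is a cross. The letter $j$ denotes points of $\Delta'$. The
face $Z^*$ is a polygon. Its {\em sides} and {\em corners} are identified
with the $5$-cells and $6$-cells containing $Z$.

A {\em fiber} $Y$ is a non-empty part of such a cell in one of the three
cosets of $H$ other than $H$. It is a {\em side fiber} if the cell is a side.
It is {\em full} if it contains a translate of $\Delta$ or $\Delta'$. It is
{\em complete} if $Y=\Delta+v$ and the three sets $\Delta+\{j,j',v\}$ are
duoprisms, or if the same holds with $\Delta$ and $\Delta'$ exchanged. By
(C2), $Y$ lies in one coset $\ell(Y)$ of the lattice generated by $Z$.

\begin{lemma}\label{fibers}
\begin{enumerate}
\item[i)] A fiber is a translate of $X+X'$, where $X$ is a face of
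$\pm\Delta$ and $X'$ is a face of $\pm\Delta'$. For a side fiber $Y$, one of
$X,X'$ is a point, and $[p,c]\subseteq Z\cup Y$ for all $p\in Z$, $c\in Y$.

\item[ii)] If a side fiber $Y$ lies in a coset of $A$, then every point of a
fiber in this coset of $A$ belongs to $Y$. Distinct sides with fibers $Y,Y'$
in the same coset of $H$ are parallel, and $\ell(Y')=-\ell(Y)$.

\item[iii)] Let $\Delta\times t$ be a prism of the complex. If a cell
contains $\Delta+q$ and a point $c\in q+t+A$, then it contains
$\Delta+q\pm t$, and this triangle contains $c$.

\item[iv)] A side with a full fiber is a product of a triangle and a
tetrahedron, so the fiber is complete. A coset of $H$ containing a complete
fiber contains no other complete fiber and no other side fiber.

\item[v)] Let $Y_1,Y_2,Y_3$ be fibers in the three cosets, where $Y_1,Y_2$
are side fibers and each of them lies in a cell with $Y_3$. A {\em relation}
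$p+c_1+c_2+c_3\equiv0$ with $p\in Z$, $c_m\in Y_m$ implies
$\ell(Y_3)=\ell(Y_1)+\ell(Y_2)$. It is impossible if moreover $Y_1\cup Y_2$
lies in a cell and $[p,c_3]\subseteq Z\cup Y_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) Two points of a fiber span a translate of an edge or a square of $Z$,
which gives the shape. A side fiber contains no square, by
Lemma~\ref{parity}\,iv). A point of $[p,c]$ in a second coset would have its
antipode in the third, whereas a side misses a coset by
Lemma~\ref{parity}\,i).

ii) If an edge $t$ leads from $Z$ to $Y$, then $n_t$ is maximal on $Z^*$
exactly along that side. So every cell containing $Z$ in which $t$ leads out
of $Z$ has $Y$ as a fiber.

Let $c$ be a point as in the first statement. Choose $c'\in Y$ and
$i,i'\in\Delta$ with $c+i\equiv c'+i'$. For each $j$ the cell $[c,i+j]$ is a
translate of $[c',i'+j]\subseteq Y\cup(\Delta+j)$. Hence $c-j=\pm(c'-j)$
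modulo the lattice of $\Delta$. The minus sign holds for at most one $j$. For
the plus sign the preceding remark gives $c\in Y$.

Sides using the same coset are parallel by Lemma~\ref{parity}\,ii). Since
$Z^{(2)}=H$, some cells $[c,p]\subseteq Z\cup Y$ and
$[c',p']\subseteq Z\cup Y'$ are translates. By the remark, an edge from $Z$
to $Y$ becomes an edge from $Y'$ to $Z$.

iii) The cell $[c,q]$ is a translate of $t$ or of a square of
$\Delta\times t$. So it contains a point $c\mp t$ of $q+A$, which belongs to
$\Delta+q$ by Lemma~\ref{parity}\,i). As $n_t$ vanishes on $\Delta$, (C3)
applies.

iv) Suppose that a side has fibers $\Delta+v$ and $Y$. The new points $c$ of
both adjacent sides lie in the third coset, and $c+Y+\Delta+v$ lies in the
cross, by Lemma~\ref{parity}\,i). So all these points lie in one coset of
$A$, against ii). Hence the side is $\Delta+(\Delta'\cup\{v\})$, and by (C1)
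it has the faces of a product.

Let $\Delta+v$ be complete. Every point of its coset lies in some
$j'+(v-j)+A$. So by iii) every fiber in this coset contains a translate of
$\Delta$, and a side fiber there is complete. Let $\Delta+v'$ be a second
complete fiber in the coset. If $v+v'\in A$, then $v'-j=\pm(v-j)$ for all
$j$, so $v'=v$. Otherwise the sets $v+j+A$ and $v'+j+A$ cover the coset. Its
only edges are then the $\pm(v-j)$ and the $\pm(v'-j)$, and the two lists
overlap. Using the triangles, we see that their forms are proportional modulo
the forms of $Z$. This contradicts Lemma~\ref{parity}\,iv).

v) Put $\ell_m=\ell(Y_m)$. The cell $[c_1,c_3]$ is a translate of
$[p,c_2]\subseteq Z\cup Y_2$, so $\ell_3-\ell_1=\pm\ell_2$. Likewise
$\ell_3-\ell_2=\pm\ell_1$. Since $\ell_1,\ell_2$ are linearly independent,
$\ell_3=\ell_1+\ell_2$. The further hypotheses would give
$\ell_1-\ell_2=\pm\ell_3$.
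\end{proof}

We call a side {\em full} if it has a full fiber.

\begin{lemma}\label{twofull}
If $Z^*$ has two full sides, then it is a triangle, and its third side is not
full. The three side fibers admit no relation. Up to exchanging $\Delta$ and
$\Delta'$, the corner between the full sides is a union of translates of
$\Delta$.
\end{lemma}

\begin{proof}
We refer to the parts of Lemma~\ref{fibers}. By iv), the full sides use two
cosets and all other sides use only the third. By ii), $Z^*$ is a triangle,
or a quadrilateral whose two other sides are opposite and have opposite
values of $\ell$. By v), in both cases some side fiber $Y_3$ admits no
relation with the full ones. So the sum of the three fibers lies in the
cross. Hence the full fibers are, say, $\Delta+v_1$ and $\Delta+v_2$, and
$Y_3$ lies in the coset of $A$ in $v_1+v_2+H$ which differs from the three
$v_1+v_2+j+A$.

Let $c\notin Y_3$ be a point of the third coset in a cell containing $Z$ and
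$\Delta+v_2$. By ii) and iii), $c$ lies in a triangle $\Delta+v_2\pm(v_1-j)$
of that cell. This excludes the quadrilateral, by iv). It also proves the
statement on the corner, where the sign is plus because $\{j,v_2\}$ is an
edge.

Suppose that $Y_3=\Delta+v_3$ is full. If the corner contains a point $c$ as
above, then none of the classes in $v_1+v_2+A$ is an edge. These are the only
classes of the hyperplane $H\cup(v_3+H)$ which are not sums in the third
side, so Lemma~\ref{parity}\,iv) is violated. Hence each of the three corners
is $\Delta$ plus five points, and by (C1) it has the faces of a product of
simplices.

Write $\Delta'=\{0,b,b'\}$. The polygons of $\Delta+\{0,b,v_1\}$ and
$\Delta+\{0,b',v_1\}$ now have three full sides as well, so they are
triangles. Their corners and those of $Z^*$ give, for each
$t\in T=\{b,b',v_1,v_2,v_3\}$, a point where $n_t<1/2$ and the four other
forms equal $1/2$. The five forms vanish on $\Delta$, so there is a linear
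dependence $\sum_{t\in T}\lambda_tn_t=0$. Evaluating at the five points shows
that all $\lambda_t$ have the same sign. Evaluating at $b$ contradicts (C3).
\end{proof}

Let $K$ be a corner. Let $K_1,K_2$ be fibers of its two sides and let $K_3$
be its part in the third coset. A {\em companion} of a square $s=a\times b$
of $Z$ is a cube of $K$, or a duoprism of $K$ other than $Z$, containing $s$.
There are three kinds.
\begin{enumerate}
\item[(I)] A duoprism sharing a prism with $Z$. Its other points form a
translate of $\Delta$ or $\Delta'$ in one fiber.
\item[(II)] A cube. Its other points form a translate of $s$ in $K_3$.
\item[(III)] A duoprism meeting $Z$ only in $s$. At $p\in s$ it has further
edges $t\perp b$ and $t'\perp a$. By Lemma~\ref{fibers}\,i), the point
$c=p+t+t'$ lies in $K_3$, and $p+t$, $p+t'$ lie in $K_1,K_2$ in some order.
\end{enumerate}

\begin{lemma}\label{corner}
\begin{enumerate}
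\item[i)] If neither $K_1$ nor $K_2$ is full and all nine squares of $Z$ have
companions, then $K_3$ is complete.
\item[ii)] If $K_1=\Delta+v$ and $K_2$ is not full, then no companion of kind
{\rm(I)} meets $K_3$. Moreover, for each side $b$ of $\Delta'$ at most one of
the three squares $a\times b$ lies in a cube of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that parallel edges of $\Delta$ and of a translate of $-\Delta$ in the
same cell do not form a square, since they lie in an octahedron.

i) If there is a companion of kind (III), then $K_3=\{c\}$. Otherwise
$c+h\in K$ or $c-h\in K$, where $h$ is an edge of $Z$ issuing from a suitable
$p\in s$, say an edge of $\Delta$. In the first case $h\perp t$ by (C3), and
the side fiber of $p+t$ contains a square. In the second case $p+h$ lies in
the square $[p,c]$. Both are impossible. Now $K_1,K_2$ are edges and $K_3$ is
a point, so no other square has a companion.

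Hence all companions lie in $Z\cup K_3$. Write $K_3$ as a translate of
$X+X'$. It is full, since otherwise at most one square has a companion. Say
$X=\Delta$. Unless $X'=\Delta'$, each side $b$ of $\Delta'$ lies in a
companion $\Delta+(b\cup\{v\})$, with the exception of $b$ parallel to $X'$
when $X'$ is an edge. If $X'$ is a point, this says that $K_3$ is complete.
Otherwise $Z+K_3$ covers the coset, so all edges of that coset join $Z$ and
$K_3$. Up to sign there is one such edge if $X'=\Delta'$. In the other cases
there are three, linked by the triangles $b\cup\{v\}$. Their forms are
proportional modulo the forms of $Z$, against Lemma~\ref{parity}\,iv).

ii) Suppose that a companion of kind (I) has a translate of $\Delta'$ in
$K_3$. The sums $p+c_3$ within it cover two cosets of $B$, while $K_1+c_2$
meets three of the four, for $c_2\in K_2$. This gives a relation forbidden by
Lemma~\ref{fibers}\,v).

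Suppose that $\Delta+q\subseteq K_3$. Since $K_2$ is not full,
Lemma~\ref{fibers}\,iii) shows that $c_2+q$ lies in none of the three sets
$v+j+A$. This determines the coset $q+A$. Two cubes over the same $b$ would
give both $\Delta+q$ and $\Delta+q+b$ in $K_3$, which is therefore
impossible.

Finally, suppose that $\Delta+\{j,j',q\}$ is a companion. No second side uses
the coset of $K_1$, and the sides using the coset of $K_2$ are parallel. So
some side has a fiber $Y$ in the third coset. Lemma~\ref{fibers}\,iii), with
$t=q-j$ or $t=q-j'$, shows that $Y$ is full. By Lemma~\ref{twofull} there is
no relation between $K_1,K_2,Y$, so $Y$ lies in $q+A$. Then $Y=\Delta+q$ by
Lemma~\ref{fibers}\,ii), and three sides pass through one corner. This is
absurd.
\end{proof}

A {\em ratio} on a duoprism is a scaling of it up to a constant factor.

\begin{proposition}\label{ratios}
There is a $\Gamma$-invariant choice of ratios on all duoprisms such that
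every $5$-cell has a scaling inducing them.
\end{proposition}

\begin{proof}
Choose any scalings $w_D$ of the $5$-cells. Let $s=a\times b$ be a square of
a $6$-cell $K$ which lies in no cube of $K$. The $5$-, $4$- and $3$-cells
between $s$ and $K$ are the vertices, edges and facets of a $3$-polytope.
Give the vertex $D$ the value $\log\bigl(w_D(b)/w_D(a)\bigr)$, and consider
the boundary of the union of those facets which are triangular $b$-prisms.
Along this cycle the increments sum to zero. By Lemma~\ref{factors} they
vanish except on duoprisms. We obtain:
\begin{enumerate}
\item[$(**)$] If $s$ lies in just one duoprism of $K$, the two facets of $K$
containing that duoprism agree on $s$, up to a factor. If $s$ lies in just
two, both in a facet $\Delta\times T$ with $T$ a tetrahedron, then the two
other facets containing them agree on $s$, up to a factor.
\end{enumerate}

By Lemma~\ref{factors}, all scalings of a side of $Z^*$ which is not full
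induce the same ratio on $Z$. By Lemma~\ref{twofull} such sides exist and are
consecutive. By $(**)$ and Lemma~\ref{corner}\,i), two adjacent ones give the
same ratio unless $K_3$ is complete at their corner. In that event
Lemma~\ref{fibers}\,iv) shows that no side uses the coset of $K_3$. Then
$Z^*$ is a parallelogram without full sides and has no second corner of this
kind, so we can go around it the other way. Thus all sides which are not full
give the same ratio, and we choose this one.

It remains to treat a $5$-cell $\Delta\times T$ with $T$ a tetrahedron. It is
a full side for four duoprisms. If at one end of $(\Delta\times T)^*$ the
adjacent side is full for one of them, then by Lemma~\ref{twofull} it is full
for all four, and this cannot happen at both ends. So let $K$ be an end where
none of the four adjacent sides is full.

Fix an edge $b$ of $T$. A companion of $a\times b$ of kind (III) for one face
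of $T$ through $b$ is of kind (I) for the other. So by
Lemma~\ref{corner}\,ii), some square $a\times b$ lies in no cube of $K$ and
in no duoprism of $K$ outside $\Delta\times T$. By $(**)$, the chosen ratios
of the two duoprisms through it agree on this square. Hence the scaling of
$\Delta\times T$ which induces one of the four ratios induces all of them.
\end{proof}

\section{Proof of Theorem~\ref{nonfree}}\label{sec:end}

Choose the scalings of the $5$-cells as in Proposition~\ref{ratios}, and let
$K$ be a $6$-cell. Then $\Sigma(K)$ vanishes on duoprisms, so by
Lemma~\ref{factors} it has the form \eqref{form}. Its residue $M$ is a
$3$-cycle of cubes. We show that $M=0$.

Any two cubes of $K$ have a common edge direction. Indeed, let $C\ni0$ be a
cube with edges $a,b,c$. By Lemma~\ref{parity}\,i), a facet $D\supset C$ of
$K$ meets two further cosets $x,y$ of $\langle a,b,c\rangle$. A point of $K$
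in $x+y$ would lie in $D^{(3)}$, hence in $D$, against
Lemma~\ref{parity}\,iv). So $K$ meets at most seven cosets. Two vertices of
any other cube thus lie in the same coset, and (C2) applies.

Suppose that $M\ne0$. At a vertex $p$ of $M$ its cubes are pairwise
intersecting triples of edges, and every pair in a triple lies in another
triple. Take triples $abc$, $abx$ and $bcy$ with $x\ne c$ and $y\ne a$.
Either $x=y$, or the second triple through $ax$ is $axc$ or $axy$. In each
case one of $x,y$, call it $e$, is orthogonal to $a$, $b$ and $c$.

By Lemma~\ref{parity}\,iv) the resulting $4$-box lies in no proper face of
$K$, so $K$ is symmetric about its center $o$. If $v,v+e\in K$, then $v$ and
$2o-v-e$ are points of $K$ symmetric about the center of the cube $abc$. So
$v$ belongs to this cube. Thus every $e$-prism of $K$ lies in the $4$-box,
and none has dimension $4$. Hence $\Sigma_e=0$ and $M_e=0$, although $e$ is
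an edge of $M$. This contradiction proves $M=0$.

So $\Sigma(K)$ is a sum of tubes. By Lemmas~\ref{tubes} and~\ref{glue}, $K$
has a scaling which arises by changing the scalings of its facets only on
segment factors. It therefore induces the chosen ratios on all duoprisms.

Choose such scalings for all $6$-cells and consider $\Sigma(L)$. A scaling of
a product of a triangle and a tetrahedron is determined, up to a factor, by
the ratio of one duoprism. So $\Sigma(L)$ vanishes on these cells, and by
Lemma~\ref{factors} it has the form \eqref{form}. No cell of dimension $4$ or
$5$ is a product of segments, by Lemma~\ref{parity}\,iv). Hence this
representation is unique and its residue is zero. Thus $\Sigma(L)$ is a sum
of symmetric tubes, and Lemmas~\ref{tubes} and~\ref{glue} give a scaling of
the whole complex. \qed

\section{Some Consequences and Remarks}

Theorem~\ref{main} describes the equality cases of Minkowski's theorem in
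dimension six.

\begin{corollary}
Let $K=-K\subset\R^6$ be a convex body with no non-zero point of the lattice
$L$ in its interior. If $\vol K=2^6\det L$, then $K$ is a linear image of the
Dirichlet-Voronoi cell of some lattice.
\end{corollary}

It also follows that the cells of a six-dimensional parallelohedron are
vertex sets of lattice Delone polytopes. In particular, a $k$-cell has affine
dimension $k$. Moreover, every combinatorial type of six-dimensional
parallelohedra occurs in Voronoi's reduction theory of positive definite
forms in six variables.

Conjecture~\ref{conj} remains open for $d\ge7$. Lemmas~\ref{glue}
and~\ref{tubes} hold in every dimension, with the same proofs. The assumption
$d=6$ enters through the counting of parity classes, above all through the
fact that the subspace spanned by two independent squares has only four
cosets.

\end{document}
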